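\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bs}{\mathbf s}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
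\newcommand{\HL}{\operatorname{HL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sm}{\mathrm{sm}}

\title{A Thue--Siegel--Roth theorem for Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f:X\to S$ be a family of varieties over $\Qbar\subset\C$. Baldi, Binyamini and Urbanik proved that its Hodge generic algebraic points are dense and that, for $S\subset\PP^1$, they have density one among the integers. We show that if $f$ is smooth and projective, then all but finitely many integers are Hodge generic. For quasi-projective families over a base of any dimension we prove an analogue of Roth's theorem: the points $s$ of bounded degree in the Hodge locus that lie within $H(s)^{-\varepsilon}$ of a given algebraic point of $S$ are not Zariski dense.

The main tool is a finiteness theorem for relations among the values of arbitrary complex solutions of a $G$-connection. Its proof uses Faltings' product theorem.
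\end{abstract}

\tableofcontents

\section{Introduction}

The main results of this paper, Theorems \ref{integers}--\ref{boundary}, strengthen the density theorems of Baldi, Binyamini and Urbanik \cite{BBU} to finiteness theorems. They all come from one statement about $G$-connections, Theorem \ref{Gthm}. We begin with a consequence for the motivic conjectures.

\subsection{Main motivic results}

A polarized variation of Hodge structures has \emph{large monodromy} if its connected algebraic monodromy group is the identity component of the isometry group of the polarization. The two conjectures below are recalled in \S\ref{conjs}.

\begin{thm}\label{motivic}
Let $K$ be a number field, $S\subset\PP^1_K$ a dense open subset and $f:X\to S$ a smooth projective family. Suppose that $\V=(R^jf_*\Q)_{\rm prim}$, with $j\ge1$, has large monodromy.
\begin{enumerate}
\item[(1)] For each prime $\ell$, the $\ell$-adic Mumford--Tate conjecture holds for $\V_t$ for all but finitely many $t\in\Z$.
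\item[(2)] Suppose that the local monodromy at $\infty$ is finite. For each $\delta$, the period conjecture up to degree $\delta$ holds for $\V_t$ for all but finitely many $t\in\Z$.
\end{enumerate}
\end{thm}

By \cite{Be}, this applies to Lefschetz pencils of hypersurfaces of degree at least $3$ other than cubic surfaces. The hypothesis in (2) then holds if the fibre at $\infty$ is smooth or if the fibres have even dimension. In \cite[Thm.~1.2]{BBU} these properties are obtained on a set of integers of density one, with no condition at $\infty$.

\subsection{Algebraic Hodge generic points}

Let $S$ be a smooth irreducible quasi-projective variety over $\Qbar$ and $f:X\to S$ a quasi-projective family over $\Qbar$. As in \cite[\S6.1]{BBU}, we shrink $S$ so that $\V=R^jf_*\Q$ is a variation of mixed Hodge structures; this is unnecessary when $f$ is smooth and projective. Write $\bG_s$ for the Mumford--Tate group of $\V_s$ and $\bG$ for the generic one. The point $s$ is \emph{Hodge generic} if $\bG_s=\bG$. The other points form the \emph{Hodge locus} $\HL\subset S(\C)$.

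By \cite[Thm.~1.3]{BBU}, the set $S(\Qbar)\setminus\HL$ is analytically dense. By \cite[Thm.~6.6]{BBU}, it contains a set of positive integers of density one when $S\subset\PP^1$. In the pure case the exceptional set is in fact finite.

\begin{thm}\label{integers}
If $S\subset\PP^1$ and $f$ is smooth and projective, then all but finitely many integers are Hodge generic.
\end{thm}

All that we use about large integers is that they are close to $\infty$ relative to their height. To state the general result, embed $S$ in a projective space; a curve is embedded through its smooth completion $\overline S$. Let $H=e^h$ be the absolute Weil height and $\dist$ the Fubini--Study distance. For a point $o$, an integer $d\geq1$ and $\varepsilon>0$, put
\[
 \cA(o,d,\varepsilon)=\{s\in S(\Qbar):\ [\Q(s):\Q]\le d,\ \ \dist(s,o)\le H(s)^{-\varepsilon}\}.
\]
By Northcott's theorem, this set can accumulate only at $o$.

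\begin{thm}\label{roth}
Let $f$ be a quasi-projective family over a base of any dimension. Let $o\in S(\Qbar)$, $d\ge1$, $\varepsilon>0$ and $\cA=\cA(o,d,\varepsilon)$.
\begin{enumerate}
\item[(1)] The Zariski closure of $\cA\cap\HL$ is contained in $\HL$. In particular, every point of $\cA$ outside a proper closed subvariety of $S$ is Hodge generic.
\item[(2)] Identify the fibres of $\V$ near $o$ by parallel transport. Only finitely many groups $\bG_s$ occur for $s\in\cA$, and $\bG_s\supset\bG_o$ for all but finitely many $s\in\cA$.
\end{enumerate}
\end{thm}

This contains \cite[Thm.~1.3]{BBU}. Indeed, take \'etale coordinates centred at any $o\in S(\Qbar)$. The points near $o$ with coordinates $(1/t_1,\dots,1/t_n)$, where the $t_i$ are large integers with $\max t_i\le2\min t_i$, are Zariski dense and lie in one set $\cA(o,d,\varepsilon)$.

On a curve we can also let $o$ be a point at infinity. Say that $\V$ is \emph{of Kummer type at $o$} if, on some finite \'etale cover of $S$, the Tannakian category generated by $\V$ contains an extension of $\Q$ by $\Q(1)$ with non-trivial local monodromy at a point above $o$. This never happens when $\V$ is pure, or when its local monodromy at $o$ is finite.

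\begin{thm}\label{boundary}
Let $f$ be a quasi-projective family over a curve $S$, and let $o\in\overline S\setminus S$. If $\V$ is not of Kummer type at $o$, then $\cA(o,d,\varepsilon)\cap\HL$ is finite for all $d$ and $\varepsilon$.
\end{thm}

Appendix \ref{app} shows that in the mixed setting one cannot drop the Kummer hypothesis, the degree bound, the algebraicity of $o$, or the proximity to $o$. In the pure case one expects more: on a curve, $\HL$ should contain only finitely many points of bounded degree, with no proximity condition. We do not prove this. Also, like Roth's theorem, our results do not bound the heights of the exceptions.

\subsection{Strategy: exceptional points of very different heights}

Near $o\in S(\Qbar)$ the period matrix factors as $\bP(s)=G(s)\bP(o)$, where the entries of $G$ are $G$-functions. An extra Hodge tensor at $s$ gives a relation on $G(s)$ whose coefficients involve the uncontrolled numbers $\bP(o)$. The idea of \cite{BBU} is to eliminate $\bP(o)$ using several exceptional points at once. There the one-variable theorem of Bombieri and Andr\'e is then applied along a fixed curve in a power of $S$, so the points must be tied together, as $t,t+D,t+2D,\dots$ are. A sparse infinite set need not contain such a configuration.

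It does contain points $s_1,\dots,s_m$ of rapidly increasing heights, and we work on all of $S^m$. We first turn each relation into an algebraic vector in a fibre of a connection, lying in a fixed space $W$ of flat sections. In a suitable tensor power, $W$ accounts for a very small part of the subconnection generated by this vector. On $S^m$ the saving is large enough to pay for the transcendence of $W$. Siegel's lemma then gives an auxiliary function whose order of vanishing at $(o,\dots,o)$ is much larger than its degree. It must also vanish to high order at $(s_1,\dots,s_m)$. A Wronskian converts it into a polynomial, and the product theorem gives a contradiction.

The degree of the auxiliary function tends to infinity after the points have been chosen. Hence no bound for the heights of the Hodge tensors is needed.

At a point at infinity a logarithm uses up one relation. We show that Hodge tensors imposing just one condition come from Shimura varieties, elliptic schemes or extensions by constant Hodge structures, and we treat these separately.

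\subsection{Plan of the paper}

Section \ref{sec2} recalls the motivic conjectures and earlier work. Section \ref{sec3} collects the Diophantine tools, and Section \ref{sec4} proves Theorem \ref{Gthm}. Section \ref{sec5} contains the Hodge-theoretic lemmas, and Section \ref{sec6} proves the theorems above.

\section{Motivic conjectures: background}\label{sec2}

\subsection{Period and Mumford--Tate conjectures}\label{conjs}

Let $V$ be a primitive cohomology group of a smooth projective variety over a number field $K$, with Mumford--Tate group $\bG_V$. The \emph{$\ell$-adic Mumford--Tate conjecture} says that $\bG_{V,\Q_\ell}$ is the identity component of the Zariski closure of the Galois image.

Let $\bP$ be the matrix expressing a rational Betti basis in a de Rham basis over $K$. We say that the \emph{period conjecture up to degree $\delta$} holds if every polynomial over $K$ of degree at most $\delta$ that vanishes at $\bP$ vanishes on $\bP\,\bG_V(\C)$; compare \cite[\S2.2]{BBU}.

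On the Galois side we use the following theorem.

\begin{thm}[Cadoret--Tamagawa {\cite[Thm.~1.1]{CT}}]\label{CT}
Let $S$ be a smooth geometrically connected curve over a finitely generated field $k$ of characteristic zero. Consider a continuous representation $\pi_1(S)\to\GL_r(\Z_\ell)$ such that the image of $\pi_1(S_{\bar k})$ has perfect Lie algebra. For each $d$, and all but finitely many closed points $s$ of degree at most $d$, the image of the Galois group of $k(s)$ is open in the image of $\pi_1(S)$.
\end{thm}

The hypothesis holds if the Zariski closure of the geometric image has semisimple identity component. Indeed, the Lie algebra of the image is then an ideal of a semisimple Lie algebra.

\subsection{Related work}

If Hodge classes are absolute Hodge, as they are for abelian varieties, then Theorem \ref{CT} implies Theorem \ref{integers}, and even finiteness for all points of bounded degree. For general families, the closest unconditional results we know are those of \cite{BBU}; see \S2.4 there for the earlier literature. The report \cite{JS} mentions recently announced results on fields of definition of Hodge loci. We have not seen these and do not use them.

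The study of values of $G$-functions close to the origin goes back to Siegel, Galochkin and Bombieri \cite{Bo}. Andr\'e \cite[Ch.~IX]{An89} applied it to locally invariant periods of strongly degenerating families. Using several points at once is due, in this context, to D\`ebes--Zannier \cite{DZ} and to \cite{BBU}. Our use of symmetric powers and Wronskians comes from the Siegel--Shidlovskii method. The overall scheme is Roth's, in the form given to it by Faltings \cite{Fa} and Faltings--W\"ustholz \cite{FW}. The field of sequences of small height in Lemma \ref{small} is modelled on Vojta's moving targets \cite{Vo}.

\section{$G$-connections and height bounds}\label{sec3}

For a finite tuple $a=(a_i)$ in a number field $K$ put
\[
 h(a)=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\log\max(1,\max_i|a_i|_v),
\]
where $|\cdot|_v$ extends a standard absolute value of $\Q$. The height of a polynomial is that of its tuple of coefficients. Liouville's inequality reads $\bigl|\log|a|\bigr|\le[\Q(a):\Q]\,h(a)$ for $a\ne0$.

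\subsection{$G$-connections, after Andr\'e and Baldassarri}

Let $E$ be a vector bundle on $S$ with a regular singular integrable connection, all over $\Qbar$. Pass to an affine open subset with a frame of $E$ and \'etale coordinates $z=(z_1,\dots,z_n)$. There are matrices $A_\alpha$ of regular functions such that $\partial^\alpha\phi/\alpha!=A_\alpha\phi$ for all local flat sections $\phi$. Choose a model $\operatorname{Spec}R$ of finite type over an open subscheme of $\operatorname{Spec}\mathcal O_K$, with geometrically integral fibres, on which $z$ is \'etale and the connection is defined.

\begin{defn}
$E$ is a \emph{$G$-connection} if there are a constant $c$ and integers $1\le q_T\le e^{cT}$ such that $q_TA_\alpha$ has entries in $R$ whenever $|\alpha|\le T$.
\end{defn}

This is Galochkin's condition, that is, finiteness of the size. For (1) and (2) below see \cite{AB,DV}. For (3) see \cite[Ch.~IV--V]{An89} or \cite{DGS}.

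\begin{thm}\label{Gfacts}
\begin{enumerate}
\item[(1)] The condition is independent of the choices. It is preserved by sums, tensor products, duals, subquotients, extensions and pull-back to finite \'etale covers.
\item[(2)] Gauss--Manin connections of smooth projective families over $\Qbar$ are $G$-connections.
\item[(3)] On a curve, a $G$-connection has quasi-unipotent local monodromy. Suppose it is unipotent at $o$. In a local parameter $z$ and a frame of the canonical extension, there is a fundamental matrix $G(z)z^N$ with $N$ nilpotent and $G(0)=1$, and the entries of $G$ are $G$-functions.
\end{enumerate}
\end{thm}

In the next lemma it is essential that the coefficient of $Th(s)$ does not depend on $D$.

\begin{lem}\label{taylor}
Let $E$ be a $G$-connection, with frame and coordinates as above, and let $d\ge1$. There is a constant $C_0$ with the following property. Let $[K(s):\Q]\le d$ and let $\phi$ be a flat section near $s$ with $\phi(s)$ algebraic. For $D,T\ge1$, the tuple of Taylor coefficients of order at most $T$ of $\phi^{\otimes D}$ at $s$ has height at most
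\[
 C_0T(h(s)+D)+D\,h(\phi(s)).
\]
\end{lem}

\begin{proof}
Let $\xi$ be a finite tuple generating the ring $R$, and put $\|s\|_v=\max(1,|\xi(s)|_v)$. By induction, the entries of $\alpha!A_\alpha$ are integer polynomials in $\xi$ of degree at most $c|\alpha|$ and length at most $c^{|\alpha|}|\alpha|!$, for some $c$. For $|\alpha|\le T$ it follows that
\[
 |A_\alpha(s)|_v\le
 \begin{cases}
 (cn\|s\|_v^{c})^{|\alpha|}& v\mid\infty,\\
 \|s\|_v^{(c+d)|\alpha|}& v\mid p,\ \|s\|_v>1,\\
 |q_T|_v^{-1}& v\mid p,\ \|s\|_v=1.
 \end{cases}
\]
In the second case we used $|\alpha!|_v^{-1}\le p^{|\alpha|}$ and $\|s\|_v\ge p^{1/d}$. The coefficient of index $\alpha$ of $\phi^{\otimes D}$ is the sum of the tensors $\bigotimes_jA_{\alpha_j}(s)\phi(s)$ over $\alpha_1+\dots+\alpha_D=\alpha$. There are at most $e^{nDT}$ terms. Now sum over $v$ and use $h(\xi(s))\ll h(s)+1$.
\end{proof}

At a point $o\in S(\Qbar)$ with $z(o)=0$, we put $G(z)=\sum A_\alpha(o)z^\alpha$ and $N=0$. In this case, as in Theorem \ref{Gfacts}(3),
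\begin{equation}\label{Gheight}
 \text{the Taylor coefficients of $G$ of order at most $T$ have joint height $O(T)$.}
\end{equation}

\subsection{Faltings' product theorem}

\begin{thm}[Faltings \cite{Fa}; Evertse {\cite[\S1, Corollary]{Ev}}]\label{product}
Given $m\ge2$, $n'\ge1$ and $0<\tau\le1$, there is a constant $c$ with the following property. Let $d_1,\dots,d_m$ be positive integers with $d_i\ge cd_{i+1}$. Let $\Theta\ne0$ be a polynomial over a number field $K$ in $m$ blocks of $n'$ variables, of degree at most $d_i$ in the $i$-th block. Suppose that $\partial^\alpha\Theta$ vanishes at the algebraic point $(\xi_1,\dots,\xi_m)$ whenever $\sum|\alpha_i|/d_i\le\tau$. Then some $\xi_i$ is a zero of a polynomial $\Pi\ne0$ of degree at most $c$, defined over an extension of $K$ of degree at most $c$, with
\[
 d_i\,h(\Pi)\le c\,(d_1+\dots+d_m+h(\Theta)).
\]
\end{thm}

The references give a proper subvariety through $\xi_i$ with bounds of this form. Specializing its Chow form gives $\Pi$.

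\section{Main result on $G$-connections}\label{sec4}

\subsection{Statement of the main theorem}

We consider two cases:
\begin{enumerate}
\item[(I)] $o\in S(\Qbar)$;
\item[(II)] $S$ is a curve and $o\in\overline S\setminus S$.
\end{enumerate}

\begin{defn}
A sequence $(s_k)$ of distinct points \emph{approximates $o$} if it lies in some $\cA(o,d,\varepsilon)$. It is \emph{generic} in an irreducible closed $\Qbar$-subvariety $Z\subset S$ if it lies in $Z$ and each proper closed subset of $Z$ contains only finitely many terms.
\end{defn}

Heights attached to two embeddings of $S$ satisfy $h'\ll h+1$. So, up to finitely many terms, the first notion is unaffected by changing the embedding or shrinking $S$ around $o$. Similarly, any lift of the sequence to a finite \'etale cover has a subsequence approximating a point above $o$.

Let $E$ be a $G$-connection, with an algebraic frame near $o$. Let $\bP$ be \emph{any} complex fundamental matrix of flat sections on a small ball around $o$, or on a slit disc in case (II). Monodromy acts on $\bP$ from the right. Let $\bL$ be the identity component of the Zariski closure of the local monodromy at $o$. It is trivial in case (I), and unipotent of dimension at most one in case (II). For $s\in Z^{\sm}$ near $o$, let $\bM_{Z,s}$ be the identity component of the Zariski closure of the image of $\pi_1(Z^{\sm}(\C),s)$.

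\begin{thm}\label{Gthm}
Let $(s_k)$ approximate $o$ and be generic in $Z$. Let $R_k$ be polynomials of bounded degree, with coefficients in number fields of bounded degree, such that $R_k$ vanishes on $\bP(s_k)\bL$. Then $R_k$ vanishes on $\bP(s_k)\bM_{Z,s_k}$ for all large $k$.
\end{thm}

Nothing is assumed about the heights of the $R_k$. For the rest of this section we suppose, after passing to a subsequence, that the conclusion fails for every $k$.

\subsection{Preliminary constructions}

\subsubsection{Reduction to linear relations}

Let $\delta$ bound the degrees of the $R_k$. The monomials of degree at most $\delta$ in the entries of $\bP$ form a flat section $\mathbf p$ of a $G$-connection. Each $R_k$ is a vector in the fibre at $s_k$ of the dual connection. From now on $E$ denotes this dual and $\rho$ its rank. Let $W$ be the space of its flat sections near $o$ that annihilate the $\bL$-orbit of $\mathbf p$. The flat section $\phi_k$ through $R_k$ lies in $W$, but its $\bM_{Z,s_k}$-orbit does not.

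A finitely generated subgroup of $\GL_\rho(\C)$ has a neat subgroup of finite index \cite[Thm.~6.11]{Ra}, and any subgroup of a neat group has connected Zariski closure. Passing to a finite \'etale cover of $S$, we may thus assume that the monodromy on $Z^{\sm}$ has connected closure and that the local monodromy is unipotent.

Shrink $S$ so that it is closed in an affine space with coordinates $x$. We arrange that $x$ includes \'etale coordinates $z=(z_1,\dots,z_n)$ giving a chart centred at $o$. Put $h_k=h(x(s_k))$, so that $h_k\to\infty$. After rescaling $z$, the chart and the matrix $G$ of \eqref{Gheight} are defined on a neighbourhood of the closed unit polydisc. Discarding finitely many terms, we have
\begin{equation}\label{close}
 |z(s_k)|\le e^{-2\varepsilon h_k}
\end{equation}
for some $0<\varepsilon\le1/2$. We identify $u\in\C^\rho$ with the flat section $G(z)z^Nu$, and write $u_k$ for the vector corresponding to $\phi_k$.

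In case (I), we may assume that the $s_k$ converge to a point $\tilde o$ of the normalization of $Z$. The part of a small connected neighbourhood of $\tilde o$ lying over $Z^{\sm}$ is a connected set $\Omega$, and we may assume it contains all the $s_k$. Fix a smooth pointed algebraic curve mapping to $Z$, which sends the marked point to $o$ and a punctured neighbourhood of it into $\Omega$. In case (II), let $\Omega$ be the slit disc and let the pointed curve be $(\overline S,o)$.

The groups $\bM_{Z,s_k}$ now all act through one connected group $\bM\subset\GL_\rho(\C)$, and
\begin{equation}\label{linear}
 \exp(\C N)\subset\bM,\qquad NW\subset W,\qquad u_k\in W,\qquad \bM u_k\not\subset W.
\end{equation}
Let $K$ be a number field of definition for $S,E,Z,z$ and the pointed curve with its map. Choose number fields $K_k\supset K$ of definition for $s_k$ and $\phi_k(s_k)$, with degrees bounded by an integer $d$.

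\subsubsection{Tensor powers and elimination of constants}

Let $U_k(D)\subset(\C^\rho)^{\otimes D}$ be the span of the tensors $u^{\otimes D}$ with $u\in\bM u_k$.

\begin{lem}\label{descent}
$U_k(D)$ is the space of flat sections over $\Omega$ of a flat algebraic subbundle $E_k(D)$ of $E^{\otimes D}|_{Z^{\sm}}$. Both $E_k(D)$ and $U_k(D)$ are defined over $K_k$.
\end{lem}

\begin{proof}
By regularity, monodromy-stable subspaces correspond to flat algebraic subbundles. Thus $E_k(D)$ exists, and it is the smallest such subbundle whose fibre at $s_k$ contains $\phi_k(s_k)^{\otimes D}$. This description is invariant under $\operatorname{Aut}(\C/K_k)$, so $E_k(D)$ is defined over $K_k$.

Since $\exp(\C N)\subset\bM$, its fibre at a point of $\Omega$ is $G(z)^{\otimes D}U_k(D)$. This tends to $U_k(D)$ as $z\to0$. Hence $U_k(D)$ is the value at the marked point of a $K_k$-rational map from the fixed curve to a Grassmannian.
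\end{proof}

\begin{lem}\label{elim}
Put $m=\rho^3+1$ and let $\eta>0$. There are integers $D_*$ and $1\le D_k\le D_*$ with the following property. Write $U_k=U_k(D_k)$ and $W_k=U_k\cap W^{\otimes D_k}$. For any $k_1,\dots,k_m$, the space $\bigotimes_iW_{k_i}$ lies in a subspace $\Lambda\subset\bigotimes_iU_{k_i}$ which is defined over $K_{k_1}\cdots K_{k_m}$ and satisfies
\[
 \dim\Lambda\le\eta\prod_i\dim U_{k_i}.
\]
\end{lem}

\begin{proof}
Fix at most $\rho$ linear forms defining $W$, and let $\zeta$ be the tuple of their at most $\rho^2$ complex coefficients. Fix $k$ and put $r(D)=\dim U_k(D)$. Then $r(0)=1$, and $r(D)\le(D+1)^\rho$ because $U_k(D)$ consists of symmetric tensors.

By \eqref{linear}, one of the forms is non-zero on a dense subset of the irreducible variety $\bM u_k$. Contraction with this form therefore maps $U_k(D)$ onto $U_k(D-1)$. It kills $U_k(D)\cap W^{\otimes D}$. Hence
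\[
 \sum_{D=1}^{D_*}\frac{\dim(U_k(D)\cap W^{\otimes D})}{r(D)}
 \le\sum_{D=1}^{D_*}\Bigl(1-\frac{r(D-1)}{r(D)}\Bigr)\le\log r(D_*).
\]
So we can choose $D_k\le D_*$ with $\dim W_k/\dim U_k\le\rho\log(D_*+1)/D_*$.

By symmetry, $W_k$ is the common kernel on $U_k$ of the contractions in the first factor with all the forms. By Lemma \ref{descent}, it is thus the kernel of a matrix whose entries are $K_k$-linear in $\zeta$. Cramer's rule gives a basis of $W_k$ consisting of polynomials in $\zeta$ of degree at most $(D_*+1)^\rho$, whose coefficients are $K_k$-rational vectors of $U_k$.

Expand the tensor products of these basis vectors in monomials in $\zeta$, and let $\Lambda$ be the span of all the coefficients. Then
\[
 \frac{\dim\Lambda}{\prod_i\dim U_{k_i}}
 \le\bigl(m(D_*+1)^\rho+1\bigr)^{\rho^2}\Bigl(\frac{\rho\log(D_*+1)}{D_*}\Bigr)^m.
\]
This tends to zero as $D_*\to\infty$, because $m>\rho^3$.
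\end{proof}

\subsubsection{Subvarieties of small height}

The product theorem will produce a subvariety of small height through one of our points. To get a contradiction, we work on subvarieties that are already minimal in this respect. When $Z$ is a curve they are just open subsets of $Z$.

Fix a non-principal ultrafilter on the set of indices. ``For most $k$'' means on a set belonging to it, and limits in the next lemma are taken along it.

\begin{lem}\label{small}
There are integers $n',g\ge1$ and rational linear forms $y=(y_1,\dots,y_{n'})$ in $x$ with the following property. For most $k$ there are a polynomial $Q_k(y)$ and an irreducible closed subvariety $Y_k$ of $\{Q_k(y)\ne0\}\subset S$, with $s_k\in Y_k\subset Z^{\sm}$, such that:
\begin{enumerate}
\item[(a)] The algebra $\mathcal O(Y_k)$ is \'etale and free of rank $g$ over $\Qbar[y,1/Q_k]$. In a suitable basis, $x_j$ acts by $X_{k,j}/Q_k$, where $X_{k,j}$ is a matrix of polynomials in $y$. All these data are defined over number fields of bounded degree. The $Q_k$ and $X_{k,j}$ have bounded degree, and the joint height $b_k$ of their coefficients satisfies $b_k/h_k\to0$.
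\item[(b)] The monodromy of $E$ on $Y_k$ is Zariski dense in $\bM$.
\item[(c)] For each $c$ there is $\kappa>0$ such that, for most $k$, no non-zero polynomial of degree at most $c$ and height at most $\kappa h_k$, over a number field of degree at most $c$, vanishes at $y(s_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbb F$ be the ultrapower of $\Qbar$. Let $\Bbbk\subset\mathbb F$ consist of the classes of sequences $(a_k)$ of bounded degree with $h(a_k)/h_k\to0$. This is an algebraically closed field containing $\Qbar$.

The sequence $(s_k)$ defines a point $s\in Z(\mathbb F)$. Let $Y$ be its Zariski closure over $\Bbbk$, and $n'=\dim Y$. We have $n'\ge1$ because $s\notin Z(\Bbbk)$. By genericity, $Y$ lies in no proper closed $\Qbar$-subvariety of $Z$.

Noether normalization gives linear forms $y$ defining a finite map $Y\to\mathbb A^{n'}$. The coordinates of $y(s)$ are algebraically independent over $\Bbbk$. Choose $0\ne Q\in\Bbbk[y]$ such that, over $\{Q\ne0\}$, the variety $Y$ is \'etale, free and contained in $Z^{\sm}$. Replace $Q$ by a power to clear the denominators of the multiplication matrices.

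All this descends to a finitely generated $\Qbar$-subalgebra of $\Bbbk$, with spectrum $B$. The inclusion of this algebra in $\mathbb F$ is given by points $t_k\in B(\Qbar)$, which lie in any prescribed dense open subset for most $k$. Specializing at $t_k$ gives $Y_k$ and (a).

If (c) failed for some $c$, polynomials of minimal height vanishing at the $y(s_k)$ would define a non-zero element of $\Bbbk[y]$ vanishing at $y(s)$. This is impossible.

In case (II), $Y_k$ is open in $S$ and (b) is clear. In case (I), we first show that $o\in Y$. Let $\Pi\in\Bbbk[x]$ vanish at $s$, and represent it by polynomials $\Pi_k$. By \eqref{close}, we have $|\Pi_k(o)|=|\Pi_k(o)-\Pi_k(s_k)|\le e^{-\varepsilon h_k}$ for most $k$. Since $\Pi(o)\in\Bbbk$, Liouville's inequality forces $\Pi(o)=0$.

Now choose a resolution of $Y$ and a $\Bbbk$-point on it above $o$. Enlarge the subalgebra so that $B$ is smooth and the resolution spreads out to a family $\mathcal Y\to B$ with connected fibres, which is the complement of a relative normal crossings divisor in a smooth projective family. We may assume that the point spreads out to a section. Thus $\mathcal Y\to B$ is a topological fibration with a section, and the dominant map $\mathcal Y\to Z$ contracts this section to $o$.

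The group $\pi_1(\mathcal Y)$ is generated by the fundamental groups of a fibre and of the section. The latter acts trivially on $E$. So each fibre has the same monodromy group as $\mathcal Y$. A dominant map of smooth connected varieties induces a map of fundamental groups with image of finite index. The closures of the monodromy groups of $Y_k$, $\mathcal Y_{t_k}$, $\mathcal Y$ and $Z^{\sm}$ therefore have the same dimension. Since $\bM$ is connected, (b) follows.
\end{proof}

\subsection{Proof of Theorem \ref{Gthm}}

\subsubsection{Choice of parameters}

Take $C_0$ from Lemma \ref{taylor}, for the height $h(x(s))$. Put $m=\rho^3+1$ and define $\theta$ by
\begin{equation}\label{theta}
 \varepsilon\theta=d^m(m+1)(mC_0+1)+d(m+1)+2.
\end{equation}
Apply Lemma \ref{elim} with $\eta=\frac13\theta^{-mn}$.

Let $\sigma>0$ be small. In any set belonging to the ultrafilter we can find $m$ indices, which we relabel $1,\dots,m$, such that Lemma \ref{small}(a),(b) hold for them and
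\begin{equation}\label{lac}
 1/h_i\le\sigma,\qquad b_i/h_i\le\sigma,\qquad h_i/h_{i+1}\le\sigma.
\end{equation}
Finally let $L$ be a large real number.

Below, $C$ and $C_1$ denote constants independent of $\sigma$, of the chosen indices and of $L$. The value of $C$ may increase from line to line. The symbols $O(1)$ and $o(L)$ refer to $L\to\infty$ with the indices fixed. In particular, they absorb the heights of $\phi_i(s_i)$ and of $\Lambda$.

Put $\bs=(s_1,\dots,s_m)$ and $K'=K_1\cdots K_m$, so that $[K':\Q]\le d^m$. On $S^m$ we have blocks of coordinates $z^{(1)},\dots,z^{(m)}$. For a multi-index $\alpha=(\alpha_1,\dots,\alpha_m)$ put $\|\alpha\|=\sum h_i|\alpha_i|$. The \emph{index} of a holomorphic function at a point is the least $\|\alpha\|$ for which its Taylor coefficient is non-zero. The index is unchanged by coordinate changes within the blocks. It does not decrease on restriction to a product of submanifolds.

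\subsubsection{The auxiliary function}

Consider the external tensor product $\mathcal E$ of the $E^{\otimes D_i}$. Over $(Z^{\sm})^m$ it has the flat subbundle $\mathcal E'=\boxtimes_iE_i(D_i)$, of rank $r=\prod\dim U_i\le C$. Put
\[
 \mathcal G=\bigotimes_iG(z^{(i)})^{\otimes D_i},\qquad \phi=\bigotimes_i\phi_i(z^{(i)})^{\otimes D_i}.
\]
Choose a set $J$ of $r$ coordinates of $\mathcal E$ that restrict to a basis of the dual of $\mathcal E'_{\bs}$.

We look for a row vector $p$ of polynomials over $K'$, supported on $J$ and of degree at most $L/h_i$ in $z^{(i)}$, such that
\begin{equation}\label{vanish}
 p\,\mathcal G\lambda\ \text{ has index at least $\theta L$ at the origin, for all $\lambda\in\Lambda$.}
\end{equation}
This is a linear system over $K'$. The number of unknowns is asymptotic to $r\prod_i(L/h_i)^n/n!$. The number of equations is at most $(1+o(1))\dim\Lambda\prod_i(\theta L/h_i)^n/n!$. By the choice of $\eta$, there are at least twice as many unknowns as equations for large $L$.

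Only Taylor coefficients of $G$ of order at most $\theta\sigma L$ occur in the system. By \eqref{Gheight}, its height is at most $C\sigma L+o(L)$. Siegel's lemma \cite[\S2.9]{BG} gives a solution $p\ne0$ with
\begin{equation}\label{hp}
 h(p)\le C\sigma L+o(L).
\end{equation}

\subsubsection{Vanishing at the exceptional points}

\begin{lem}\label{extrap}
If $\sigma$ is small enough and $L$ is large, then $\Phi=p\,\phi$ has index greater than $(m+1)L$ at $\bs$.
\end{lem}

\begin{proof}
Let $\|\alpha\|\le(m+1)L$, and let $a\in K'$ be the corresponding Taylor coefficient of $\Phi$ at $\bs$.

The Taylor coefficients of $p$ at $\bs$ have joint height at most $\sum_i(L/h_i)h_i+C\sigma L+o(L)$. By Lemma \ref{taylor}, the relevant ones of $\phi$ have joint height at most
\[
 \sum_iC_0\frac{(m+1)L}{h_i}(h_i+D_*)+O(1)\le m(m+1)C_0L+C\sigma L+O(1).
\]
Hence $h(a)\le(m+1)(mC_0+1)L$. If $a\ne0$, Liouville's inequality gives
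\begin{equation}\label{lower}
 \log|a|\ge-d^m(m+1)(mC_0+1)L.
\end{equation}

For the upper bound, fix a basis $(\lambda_\nu)$ of $\Lambda$. By \eqref{hp}, the function $p\,\mathcal G\lambda_\nu$ is bounded by $\exp(C\sigma L+o(L))$ on the unit polydisc, and so are its Taylor coefficients at the origin. By \eqref{vanish},
\begin{equation}\label{upper}
 \log|p\,\mathcal G\lambda_\nu|\le-\varepsilon\theta L+C\sigma L+o(L)
 \quad\text{where all }|z^{(i)}|\le\tfrac12e^{-\varepsilon h_i}.
\end{equation}
By \eqref{linear} we have $(z^Nu_i)^{\otimes D_i}\in W_i$. Therefore $\phi=\sum_\nu c_\nu\,\mathcal G\lambda_\nu$, with functions $c_\nu$ independent of $L$. They are constants in case (I), and polynomials in the $\log z^{(i)}$ in case (II).

Consider the polydisc centred at $\bs$ with radius $\frac12e^{-dh_i}$ in the $i$-th block. By \eqref{close} it lies in the region of \eqref{upper}. In case (II) it avoids $z^{(i)}=0$, because $|z(s_i)|\ge e^{-dh_i}$. So the $c_\nu$ are holomorphic and bounded on it. Cauchy's inequality gives
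\[
 \log|a|\le\bigl(-\varepsilon\theta+d(m+1)+1\bigr)L.
\]
By \eqref{theta} this contradicts \eqref{lower}. Hence $a=0$.
\end{proof}

\subsubsection{A Wronskian}

Put $\bY=Y_1\times\dots\times Y_m$. This is an irreducible affine variety with \'etale coordinates $y^{(1)},\dots,y^{(m)}$. Choose a field $K''\supset K'$ of degree at most $C$ over which the data of Lemma \ref{small}(a) for all the $Y_i$ are defined. By Lemma \ref{small}(b), the monodromy on $\bY$ is dense in $\bM^m$. Therefore
\begin{equation}\label{cyclic}
 \text{no proper flat subbundle of $\mathcal E'|_{\bY}$ contains $\phi(\bs)$.}
\end{equation}

Choose $\beta$ of minimal total order such that $p'=\partial^\beta p/\beta!$ is not identically zero on $\bY$. It exists because $p$ is a non-zero vector of polynomials, and $\|\beta\|\le mL$. By Leibniz' rule, $\partial^\beta\Phi/\beta!$ restricts on $\bY$ to $\Psi=p'\phi|_{\bY}$. By Lemma \ref{extrap}, $\Psi$ has index at least $L$ at $\bs$. The bound \eqref{hp} holds for $p'$ as well. By the choice of $J$, the vector $p'$ defines a non-zero section of the dual of $\mathcal E'|_{\bY}$.

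The covariant derivatives $\nabla_y^\gamma p'$ of this section generically span a flat subbundle $\mathcal H$ of the dual, of some rank $1\le r'\le r$. The derivatives with $|\gamma|<r$ suffice, since the spans increase strictly with the order until they stabilize. Choose a generic basis $a_1,\dots,a_{r'}$ among them. Each $a_\nu(\phi)$ is a derivative of $\Psi$ of order less than $r$. It therefore has index at least $L-rh_m$ at $\bs$.

Fix, independently of $L$, global sections $\mathbf e_1,\dots,\mathbf e_r$ of $\mathcal E'|_{\bY}$ over $K''$ that form a basis at $\bs$. After renumbering, the first $r'$ of them give a basis of $\mathcal E'/\mathcal H^\perp$ at $\bs$. Then
\[
 \Delta=\det\bigl(a_\nu(\mathbf e_\mu)\bigr)_{\nu,\mu\le r'}
\]
is a non-zero regular function on $\bY$.

Near $\bs$, write $\phi\equiv\sum_{\mu\le r'}\psi_\mu\mathbf e_\mu$ modulo $\mathcal H^\perp$, with $\psi_\mu$ holomorphic. By \eqref{cyclic}, some $\psi_\mu(\bs)$ is non-zero. Cramer's rule expresses $\Delta\psi_\mu$ as a holomorphic linear combination of the $a_\nu(\phi)$. Hence $\Delta$ has index at least $L-rh_m\ge L/2$ at $\bs$.

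By the chain rule, $\Delta$ is a polynomial of degree at most $r$ in the $z$-derivatives of order less than $r$ of the entries of $p'$. Its coefficients belong to a finite subset of $K''[\bY]$ independent of $L$. Multiply $\Delta$ by a fixed power of $\prod_iQ_i(y^{(i)})$. It is then the restriction of a polynomial in $x^{(1)},\dots,x^{(m)}$, of degree $\delta_i\le rL/h_i+O(1)$ in $x^{(i)}$ and of height at most $C\sigma L+o(L)$.

\subsubsection{Application of the product theorem}

In this polynomial substitute for $x^{(i)}_j$ the matrix $X_{i,j}/Q_i$, acting on the $i$-th factor of a tensor product of rank $g^m$. Multiply by $\prod_iQ_i^{\delta_i}$ and take the determinant. The result is a polynomial $\Theta\in K''[y^{(1)},\dots,y^{(m)}]$, equal to the norm of $\Delta\prod_iQ_i^{\delta_i}$.

It is non-zero because $\bY$ is irreducible. Near $y(\bs)$ the norm is a product over the sheets of an \'etale cover, so $\Theta$ has index at least $L/2$ at $y(\bs)$. Its degree in $y^{(i)}$ is at most $C_1L/h_i$, with $C_1\geq1$. Estimating with Gauss norms at the finite places and $\ell^1$-norms at the infinite ones, we get from \eqref{lac}
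\[
 h(\Theta)\le C\sigma L+C\sum_i\delta_i(b_i+1)+o(L)\le C\sigma L+o(L).
\]

Put $d_i=\lceil C_1L/h_i\rceil$. For large $L$ we have $d_i\le2C_1L/h_i$ and $d_i/d_{i+1}\ge1/(2\sigma)$. Thus Theorem \ref{product} applies with $\tau=1/(5C_1)$, provided $\sigma$ is small. It gives an index $i$ and a polynomial $\Pi\ne0$ vanishing at $y(s_i)$. This polynomial has degree at most $C$, is defined over a field of degree at most $C$, and satisfies $d_ih(\Pi)\le C\sigma L+o(L)$. For large $L$ we conclude that
\[
 h(\Pi)\le C\sigma h_i.
\]

The final constant $C$ depends neither on $\sigma$ nor on the indices. Let $\kappa$ be given by Lemma \ref{small}(c) for $c=C$. We were free to take $\sigma<\kappa/C$, and to choose the indices among those for which (c) holds. This contradiction proves Theorem \ref{Gthm}. \qed

\section{Hodge-theoretic recollections}\label{sec5}

\subsection{Mumford--Tate groups and monodromy}

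All variations of mixed Hodge structures are admissible and graded-polarizable, and have an integral structure. Let $\V$ be one on a smooth connected variety. Passing to a finite \'etale cover, we assume in this section that its monodromy is neat. Let $\bM$ be the Zariski closure of the monodromy group.

For each $s$ we regard $\bM$, $\bG_s$ and $\bG$ as connected $\Q$-subgroups of $\GL(\V_s)$, with Lie algebras $\mathfrak m$, $\fg_s$ and $\fg$. By \cite[Lem.~4, Thm.~1]{An92}, we have $\bG_s\subset\bG$, and $\bM$ is a normal subgroup of $\bG$. Every rational representation of $\bG$ defines a variation. If $\bM$ acts trivially, this variation is constant by the theorem of the fixed part. Applying this to a faithful representation of $\bG/\bM$ gives
\begin{equation}\label{GMG}
 \bG=\bM\,\bG_s\quad\text{for every }s.
\end{equation}

Put $\T=\bigwedge^\bullet\operatorname{End}(\V)$. Let $v\in\T_s$ be a rational vector spanning a Hodge substructure, say of type $(p,p)$. We call $v$ \emph{exceptional} if $\bM(\C)v\not\subset F^p$. We let $c(v)$ be the rank of
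\[
 \mathfrak m_\C\longrightarrow\T_{s,\C}/F^p,\qquad X\mapsto Xv.
\]

\subsection{Preliminary Hodge-theoretic lemmas}

\begin{lem}\label{exc}
If $s\in\HL$, then a generator $v$ of $\bigwedge^{\rm top}\fg_s\subset\T_s$ is exceptional.
\end{lem}

\begin{proof}
Suppose not. The span of $\bM v$ is a rational subspace contained in $F^p\cap W_{2p}$, and it is $\bG$-stable by \eqref{GMG}. It defines a variation which has type $(p,p)$ at $s$, hence everywhere. So $\bG$ acts on it by scalars. In particular $\bG$ stabilizes $\Q v$, and thus normalizes $\bG_s$.

A faithful representation of $\bG/\bG_s$ now defines a variation of type $(0,0)$ at $s$, hence everywhere. So $\bG$ acts trivially on it, and $\bG=\bG_s$.
\end{proof}

The next two lemmas are needed only in case (II). In both, $S$ is a curve over $\Qbar$ and $d$ is fixed.

\begin{lem}\label{pure}
Suppose that $\V$ is a direct sum of pure variations. All but finitely many $s\in\HL\cap S(\Qbar)$ of degree at most $d$ carry an exceptional vector with $c(v)\ge2$.
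\end{lem}

\begin{proof}
Take $v$ as in Lemma \ref{exc}; it has type $(0,0)$. Suppose that $c(v)\le1$. The annihilator $\fn\subset\fg$ of $v$ is a proper subalgebra and a Hodge substructure. It contains $\fg_s$ and the centre of $\fg$.

Let $\fq$ be the orthogonal complement of $\fn\cap\fg^{\rm der}$ in $\fg^{\rm der}$ for the Killing form. Up to sign this form is a polarization, so $\fg=\fn\oplus\fq$. Also $[\fn,\fq]\subset\fq$, and hence $\fa=\fq+[\fq,\fq]$ is a non-zero semisimple ideal of $\fg$. Let $\mathbf A$ be its adjoint group. The kernel of $\fg\to\fa$ lies in $\fn$, so the image $\mathbf A_s$ of $\bG_s$ in $\mathbf A$ is a proper subgroup.

The map $X\mapsto Xv$ is an isomorphism of Hodge structures from $\fq$ onto $\fg v=\mathfrak mv$. Thus $\dim\fq_\C/F^0=c(v)\le1$. So, for some $a\ge1$, only the types $(-a,a)$, $(0,0)$ and $(a,-a)$ occur in $\fq$, the outer ones with multiplicity at most one. The bracket of a line with itself is zero, so only these types occur in $\fa$.

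If we could take $a\ge2$, Griffiths transversality would make the Hodge filtration of the variation $\fa$ flat. Its Mumford--Tate group would be constant, contrary to $\mathbf A_s\ne\mathbf A$. Hence $a=1$. Therefore $\mathbf A$, with the conjugacy class of the Hodge structures on $\fa$, is a Shimura datum.

There are finitely many possible ideals $\fa$, so fix one. After a finite \'etale cover, the period map goes from $S_\C$ to a Shimura variety for $\mathbf A$ of neat level. It is algebraic by Borel's theorem \cite{Bor}. With respect to the canonical model, it is defined over some finitely generated field $k\subset\C$. The tower of level covers gives a representation $\pi_1(S_k)\to\mathbf A(\Q_\ell)$. Its geometric image is the closure of the monodromy group, whose Zariski closure is the semisimple image of $\bM$.

By functoriality of canonical models for the subdatum defined by $\mathbf A_s$, an open subgroup of the Galois image at $s$ lies in $\mathbf A_s(\Q_\ell)$; see \cite[\S2]{UY}. If this Galois image were open in the image of $\pi_1(S_k)$, then $\mathbf A_s$ would contain the image of $\bM$. By \eqref{GMG} it would equal $\mathbf A$. So the Galois image is not open, and Theorem \ref{CT} leaves only finitely many $s$.
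\end{proof}

\begin{lem}\label{mixed}
Suppose that $\V$ is not of Kummer type at $o\in\overline S\setminus S$. Consider the points $s\in\HL\cap S(\Qbar)$ of degree at most $d$ that are Hodge generic for $\operatorname{gr}^W\V$. All but finitely many of them carry an exceptional vector $v$ such that either $c(v)\ge2$, or $v$ is fixed by every $\bM$-conjugate of the local monodromy at $o$.
\end{lem}

\begin{proof}
Let $\fu=W_{-1}\fg$, the Lie algebra of the unipotent radical. We have $\fg=\fg_s+\fu$ and $\fg_s\cap\fu\ne\fu$. Since $\fu$ is nilpotent, $\fg_s\cap\fu+[\fu,\fu]$ is a proper subspace of $\fu$, and it is $\bG$-stable. Enlarge it to a maximal proper $\bG$-stable rational subspace $\fu'$.

The quotient $A=\fu/\fu'$ is an irreducible representation of $\bG$, pure of negative weight. Up to isomorphism there are finitely many possibilities for $A$. Put $\mathbf N=\bG_s\exp(\fu')$, with Lie algebra $\fn$, so that $\fg/\fn\cong A$.

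Let $v$ generate $\bigwedge^{\rm top}\fn$. Since $A$ has no $\fg_s$-invariants, $\fn$ is its own normalizer. So $X\mapsto Xv$ embeds a Tate twist of $A_s$ in $\T_s/\Q v$. Strictness and \eqref{GMG} give
\[
 c(v)=\dim A_\C/F^0\ge\tfrac12\dim A>0.
\]
In particular $v$ is exceptional. Assume that $c(v)=1$, so that $\dim A\le2$.

The group $\bG/\exp(\fu')$ is the semidirect product of $A$ and $\mathbf N/\exp(\fu')$. Its affine action on $A$ gives an extension of variations
\[
 0\to A\to\mathbb E\to\Q\to0
\]
and a vector $w\in\mathbb E_s$ above $1$ with stabilizer $\mathbf N$. Thus $w$ is a Hodge class, and by \eqref{GMG} it is not fixed by $\bM$.

Suppose first that the Hodge filtration of $A$ is flat. Then its monodromy is finite, hence trivial, and $A$ is a constant irreducible Hodge structure. The logarithm of the local monodromy of $\mathbb E$ is a morphism of limit mixed Hodge structures, and it induces a morphism $\Q(1)\to A$. If this were non-zero, $\V$ would be of Kummer type at $o$. So the local monodromy acts trivially on $\mathbb E$. All its conjugates lie in $\mathbf N$ and, being unipotent, they fix $v$.

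Otherwise, transversality and $c(v)=1$ force $A$ to have rank two and types $(-1,0),(0,-1)$. It is then the homology of a non-isotrivial elliptic scheme $\mathcal J$ over $S_\C$. The admissible extension $\mathbb E$ comes from an element of $\mathcal J(S_\C)\otimes\Q$ (see \cite{Sa}). This element vanishes at $s$, and $w$ is the resulting splitting.

By the Lang--N\'eron theorem, $\mathcal J(S_\C)$ is finitely generated. Choose generators, and consider the $\ell$-adic realization of the corresponding $1$-motive $[\Z^a\to\mathcal J]$ over a finitely generated field. It contains $\mathbb E\otimes\Q_\ell$. The Lie algebra of its geometric monodromy is an extension of $\mathfrak{sl}_2$ by a sum of standard representations, so it is perfect. The Galois group at $s$ fixes $w$ and $\bM$ does not, so the Galois image at $s$ is not open. By Theorem \ref{CT}, this case occurs for only finitely many $s$.
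\end{proof}

\section{Algebraic Hodge generic points and applications}\label{sec6}

\subsection{General setting}

Call $\V$ a \emph{$G$-variation} if its bundle with regular connection, together with the Hodge and weight filtrations, has a model over $\Qbar$ which is a $G$-connection. The variations $R^jf_*\Q$ of the introduction are $G$-variations. Indeed, they have de Rham models over $\Qbar$ which are generically iterated extensions of subquotients of Gauss--Manin connections of smooth projective families \cite[\S6.1]{BBU}, so Theorem \ref{Gfacts} applies. We prove Theorems \ref{roth} and \ref{boundary} for all $G$-variations.

\begin{prop}\label{key}
Let $\V$ be a $G$-variation, and let $(s_k)$ approximate $o$ and be generic in $Z$. Let $v_k\in\T_{s_k}$ be exceptional for $\V|_{Z^{\sm}}$. Then, for all large $k$, the group $\bL$ does not fix $v_k$, and $c(v_k)\le1$. In particular, no such sequence exists in case (I).
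\end{prop}

\begin{proof}
We may assume that all the $v_k$ have the same type $(p,p)$. Let $\rho$ be the rank of $\V$, and let $K$ be a number field of definition for its de Rham model. Let $\bP$ express a rational flat basis near $o$ in an algebraic frame. We write $v_k$, $\bL$ and $\bM=\bM_{Z,s_k}$ in the flat basis, where they are defined over $\Q$. We write the Hodge filtration $F^p_s$ of $\T$ in the algebraic frame, where it is defined over $K(s)$.

We have $\bP(s_k)v_k\in F^p_{s_k}$ and $\bP(s_k)\bM v_k\not\subset F^p_{s_k}$. Choose a linear form $\omega_k$ over $K(s_k)$ that vanishes on $F^p_{s_k}$ but not on $\bP(s_k)\bM v_k$. Then
\[
 R_k(g)=\det(g)^{\rho^2}\omega_k(gv_k)
\]
is a polynomial in $g$ of degree $\rho^3$ over $K(s_k)$. It does not vanish on $\bP(s_k)\bM$. If $\bL$ fixes $v_k$, it vanishes on $\bP(s_k)\bL$. By Theorem \ref{Gthm}, this happens for only finitely many $k$.

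For the second assertion we may assume that we are in case (II). Put
\[
 \Sigma(s,v)=\{g\in\GL_\rho:\ gv\in F^p_s,\ \text{and } X\mapsto gXv\bmod F^p_s\text{ has rank at least $2$ on }\mathfrak m_\C\}.
\]
The sets $\Sigma(s,v)\bL$ are the fibres of a single constructible set defined over $K$. Hence $\Sigma(s_k,v_k)\bL$ is a finite union of locally closed sets, each given by equations and inequations of bounded degree over $K(s_k)$.

By the rank condition, $\Sigma(s_k,v_k)$ meets $\bP(s_k)\bM$ in codimension at least two. Since $\bL\subset\bM$ and $\dim\bL\le1$, the set $\Sigma(s_k,v_k)\bL$ meets $\bP(s_k)\bM$ in a subset that is not Zariski dense.

Suppose that $c(v_k)\ge2$. Then $\Sigma(s_k,v_k)\bL$ contains $\bP(s_k)\bL$, so one of the locally closed pieces contains a dense subset of $\bP(s_k)\bL$. The equations of this piece all vanish on $\bP(s_k)\bL$. They cannot all vanish on $\bP(s_k)\bM$, since the piece would then contain a dense open subset of it. By Theorem \ref{Gthm}, this too happens for only finitely many $k$.
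\end{proof}

\subsection{Finiteness of the exceptions: proofs of Theorems \ref{integers}--\ref{boundary}}

\begin{proof}[Proof of Theorem \ref{roth}]
Let $\mathcal B\subset\cA$ be infinite, and let $Z$ be a positive-dimensional component of its Zariski closure. There are only countably many closed $\Qbar$-subvarieties, so $\mathcal B$ contains a sequence $(s_k)$ generic in $Z$. By Lemma \ref{exc} and Proposition \ref{key}, the point $s_k$ is Hodge generic for $\V|_{Z^{\sm}}$ for all large $k$.

For (1), take $\mathcal B=\cA\cap\HL$; there is nothing to prove if this set is finite. Pulling $\V$ back to a resolution of $Z$, we see that $\dim\bG_t\le\dim\bG_{s_k}<\dim\bG$ for all $t\in Z(\C)$ and large $k$. Thus $Z\subset\HL$. The zero-dimensional components of the closure are points of $\mathcal B$.

Suppose that (2) fails. Then there is an infinite set $\mathcal B\subset\cA$ on which the groups $\bG_s$ are pairwise distinct, or one on which none of them contains $\bG_o$. Take $Z$ and $(s_k)$ as above. A subsequence converges, on a resolution of $Z$, to a point above $o$. On a small ball around that point the generic Mumford--Tate group is one fixed subgroup of $\GL(\V_o)$. It contains $\bG_o$ and equals $\bG_{s_k}$ for large $k$. This is a contradiction.
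\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
Suppose that a sequence in $\HL$ approximates $o$. It is generic in $S$, and we may assume that the monodromy is neat. Apply Lemma \ref{pure} and Proposition \ref{key} to the $G$-variation $\operatorname{gr}^W\V$. They show that all but finitely many terms are Hodge generic for $\operatorname{gr}^W\V$. Lemma \ref{mixed} now contradicts Proposition \ref{key} for $\V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integers}]
All but finitely many integers lie in $\cA(\infty,1,1/2)$. Apply Theorem \ref{roth}(1) if $\infty\in S$, and Theorem \ref{boundary} otherwise.
\end{proof}

\subsection{Motivic applications}

\begin{proof}[Proof of Theorem \ref{motivic}]
Here $\bM$ is semisimple, and $\bG=\mathbb G_m\bM$ is the connected group of similitudes of the polarization. By Theorem \ref{integers}, we have $\bG_t=\bG$ for all but finitely many integers $t$.

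The Galois group at $t$ acts by similitudes, and the multiplier is a non-zero power of the cyclotomic character. By Theorem \ref{CT}, the Zariski closure of its image contains $\bM_{\Q_\ell}$ for all but finitely many $t$. Its identity component is then $\bG_{\Q_\ell}$. This proves (1).

In (2) the group $\bL$ is trivial. By Theorem \ref{Gthm}, for all but finitely many $t$, every polynomial $R$ over $K$ of degree at most $\delta$ that vanishes at $\bP(t)$ vanishes on $\bP(t)\bM(\C)$. The comparison isomorphism matches the Betti and de Rham polarizations up to the factor $(2\pi i)^{\pm j}$. Hence $\bP(t)\bM(\C)=c\,g\,\bM(\C)$, where $g$ is an algebraic matrix and $c$ is a transcendental scalar.

For each $\mu\in\bM(\Qbar)$, the polynomial $\lambda\mapsto R(\lambda g\mu)$ has algebraic coefficients and vanishes at $c$. It is therefore zero. So $R$ vanishes on $\C^\times g\,\bM(\C)=\bP(t)\bG_t(\C)$.
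\end{proof}

\appendix
\section{Logarithms and the role of the hypotheses}\label{app}

For a unit $u$, let $\mathcal K(u)$ be the extension of $\Q$ by $\Q(1)$ with period $\log u$. Up to a twist, it is the $H^1$ of $\mathbb G_m$ with the points $1$ and $u$ glued. Let $p_1=2,p_2,\dots,p_a$ be the first $a\ge2$ primes. On $S=\PP^1\setminus\{0,1,\infty\}$ consider
\[
 \V=\mathcal K(t)\oplus\mathcal K(p_1)\oplus\dots\oplus\mathcal K(p_a).
\]
Its Hodge locus consists of those $t$ with a positive power in the group generated by the $p_i$. For this variation, Theorem \ref{roth} recovers Gelfond's theorem on approximation of algebraic numbers by elements of that group. The example also shows the limits of Theorems \ref{roth} and \ref{boundary}.
\begin{itemize}
\item The integers $2^k$ lie in $\HL$. So Theorem \ref{integers} fails for mixed variations.
\item The points $-2^{1/k}$ lie in $\HL$, have bounded height, and tend to $-1$. So the degree must be bounded.
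\item The rational points of $\HL$ are dense in $\mathbb R$. By Baire's theorem, $\cA(o,1,1)\cap\HL$ is infinite for a residual set of real $o$. So $o$ cannot be an arbitrary complex point.
\item By the pigeonhole principle, infinitely many rational $t\in\HL$ satisfy $|t+1|\ll h(t)^{1-a}$. So $H(s)^{-\varepsilon}$ cannot be replaced by a power of $\log H(s)$ with exponent independent of the family.
\end{itemize}

Finally, whenever $\V$ is of Kummer type at $o$, the conclusion of Theorem \ref{boundary} fails for the sum of $\V$ and a suitable constant variation. Indeed, on a cover, the category generated by $\V$ contains some $\mathcal K(cu)$. Here $c\in\C^\times$, and $u$ is a unit defined over $\Qbar$ with a pole above $o$. The solutions of $u(s)=2^k$ near this pole approximate it, and they lie in the Hodge locus of $\V\oplus\mathcal K(c)\oplus\mathcal K(2)$.

\end{document}
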